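# A sharp criterion for disorder relevance in the pinning of random polymers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a directed polymer that collects random charges at the times of a renewal process. Cheliotis and den Hollander gave a variational formula for its quenched critical curve and an entropy criterion for disorder relevance. We extend the formula to arbitrary inter-arrival laws and replace the criterion by a finite-volume one. For tail exponent $\alpha>0$, disorder is relevant if and only if the partition function at the annealed critical point has, in some finite volume, a moment of order $1/(1-\min\{\alpha,\frac12\})$ larger than one. As a consequence, the critical inverse temperature is the threshold at which the partition function martingale degenerates. We also determine all inter-arrival laws for which disorder is relevant at every temperature, which proves the conjecture of Cheliotis and den Hollander in full. Finally, for $\alpha<\frac12$ we describe the martingale at the critical temperature, and we compute that temperature exactly for $\alpha=\frac12$ and for a class of laws with $\alpha$ slightly below $\frac12$.

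## 1. Introduction and main results

### 1.1. Introduction

*I. Model.* Let $K$ be a probability distribution on $\mathbb N$. Without loss of generality, its support has greatest common divisor 1. Let $\tau=(\tau_i)_{i\ge0}$, with law $\mathbf P$, be the renewal process with $\tau_0=0$ and inter-arrival law $K$. We also view $\tau$ as a set, and put
$$u(n)=\mathbf P(n\in\tau),\qquad \bar K(n)=\mathbf P(\tau_1>n),\qquad \alpha=\sup\{a\ge0:\mathbf E\tau_1^a<\infty\}.$$
Cheliotis and den Hollander [CdH] assume that $\alpha<\infty$ and
$$\lim_{n\to\infty}\frac{\log K(n)}{\log n}=-(1+\alpha).\tag{1.1}$$
We assume (1.1) only where we say so.

The charges $(\omega_k)_{k\ge1}$, with law $\mathbb P$, are i.i.d. Their marginal $\mu_0$ has mean 0 and variance 1, and $M(\lambda)=\mathbb Ee^{\lambda\omega_1}<\infty$ for all $\lambda\in\mathbb R$. For $\beta\ge0$ and $h\in\mathbb R$, the partition function is
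$$Z_n^{\beta,h}=\mathbf E\Big[\exp\Big(\sum_{k\in\tau\cap[1,n]}(\beta\omega_k-h)\Big);\,n\in\tau\Big],\qquad Z_0^{\beta,h}=1.$$
In [CdH] the charge at $0$ is counted instead of the charge at $n$. This does not affect the free energy.

*II. Free energy and critical curves.* By superadditivity, almost surely,
$$f(\beta,h):=\lim_{n\to\infty}\frac1n\log Z_n^{\beta,h}=\sup_n\frac1n\mathbb E\log Z_n^{\beta,h}.\tag{1.2}$$
The quenched critical curve $h_c^{\rm que}(\beta)=\sup\{h:f(\beta,h)>0\}$ is finite and convex. It is bounded above by the annealed curve $h_c^{\rm ann}(\beta)=\log M(\beta)$. Disorder is *relevant* at $\beta$ if the two curves differ there, and *irrelevant* otherwise. The critical inverse temperature is
$$\beta_c=\inf\{\beta:\ h_c^{\rm que}(\beta)<h_c^{\rm ann}(\beta)\}\in[0,\infty].$$

### 1.2. Main results

*I. Notation.* Set
$$\chi=\sum_{n\ge1}u(n)^2,\qquad \vartheta=\inf\Big\{\theta\in(0,1]:\sum_nK(n)^\theta<\infty\Big\},\qquad p_\alpha=\frac1{1-(\alpha\wedge\frac12)}.$$
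Under (1.1), $\vartheta=1/(1+\alpha)$. We write $\|X\|_\theta=(\mathbb E|X|^\theta)^{1/\theta}$ and $\|X\|_0=\exp\mathbb E\log |X|$, and $H(\cdot|\cdot)$ for relative entropy.

Let $Q_{0,n}$ be the law of the pair $(I,\omega)=(\tau\cap[1,n],(\omega_k)_{k\le n})$. Let $\mathcal C_n$ be the set of laws $Q$ of such a pair with $Q(n\in I)=1$ and $H(Q|Q_{0,n})<\infty$. The second marginal of $Q$ is denoted by $Q^\omega$.

Next, put $\zeta_k=e^{\beta\omega_k}/M(\beta)$ and $\sigma^2=\operatorname{Var}\zeta_1=M(2\beta)/M(\beta)^2-1$. The variance $\sigma^2$ is continuous and strictly increasing in $\beta$. The $L^2$ threshold is
$$\beta_c^*=\inf\{\beta>0:\sigma^2\chi>1\},$$
and it vanishes exactly when $\chi=\infty$. At the annealed critical point we consider
$$Z_n=Z_n^{\beta,\log M(\beta)},\qquad W_n=\mathbf E\prod_{k\in\tau\cap[1,n]}\zeta_k .$$
The martingale $W_n$ converges to a limit $W_\infty$. We speak of *strong disorder* if $W_\infty=0$ a.s., and of *weak disorder* if $W_\infty>0$ a.s. One of the two always holds (Lemma 2.2). Our criterion is phrased in terms of the property
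$$\mathbb E[Z_n^p]>1\quad\text{for some }n\in\mathbb N.\tag{$\mathrm M_p$}$$

*II. Theorems.* The first theorem describes the critical curve for every $K$.

**Theorem 1.1.** *Let $K$ be arbitrary. Then $h<h_c^{\rm que}(\beta)$ if and only if $\|Z_n^{\beta,h}\|_\vartheta>1$ for some $n$. Equivalently, with the convention $\infty\cdot0=0$,*
$$h_c^{\rm que}(\beta)=\sup_{n}\sup_{Q\in\mathcal C_n}\frac{\beta E_Q\sum_{k\in I}\omega_k-H(Q|Q_{0,n})-(\vartheta^{-1}-1)H(Q^\omega|\mu_0^{\otimes n})}{E_Q|I|}.\tag{1.3}$$

Our main result is the following criterion.

**Theorem 1.2.** *Suppose that $\alpha>0$. For every $\beta\ge0$ the following are equivalent:*

- (a) *disorder is relevant at $\beta$;*
- (b) *$\beta>\beta_c^*$ and strong disorder holds;*
- (c) *$(\mathrm M_p)$ holds for every $p>1$;*
- (d) *$(\mathrm M_{p_\alpha})$ holds.*

Relevance at all temperatures can be decided with no hypothesis on $K$.

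**Theorem 1.3.** *Let $K$ be arbitrary. Disorder is relevant at every $\beta>0$ if and only if $\chi=\infty$ and $\vartheta<1$. If $\chi<\infty$, it is irrelevant for all $\beta<\beta_c^*$. If $\vartheta=1$, it is irrelevant for all $\beta$.*

The last two theorems concern the critical temperature itself. They show that the condition $\beta>\beta_c^*$ cannot be dropped from (b), and that the exponent in (d) cannot be raised.

**Theorem 1.4.** *Assume (1.1) with $\alpha\in(0,\frac12)$, and $\beta_c<\infty$.*

- (i) *If $\beta_c=\beta_c^*$, then strong disorder holds at $\beta_c$.*
- (ii) *If $\beta_c>\beta_c^*$, then weak disorder holds at $\beta_c$. Moreover, at $\beta_c$, $(W_n)$ is bounded in $L^p$ for all $p<p_\alpha$, while $(\mathrm M_p)$ holds for all $p>p_\alpha$.*

**Theorem 1.5.** *Both cases of Theorem 1.4 occur.*

- (i) *For every $\mu_0$ and $A\ge1$ there is an $\varepsilon>0$ with the following property. If $\alpha\in(\frac12-\varepsilon,\frac12)$ and $A^{-1}\le n^{1-\alpha}u(n)\le A$ for all $n\ge1$, then $0<\beta_c=\beta_c^*<\infty$.*
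- (ii) *If $K$ is regularly varying, $\alpha\in(0,\frac25)$ and $\beta_c^*<\infty$, then $\beta_c>\beta_c^*$.*
- (iii) *For Gaussian charges and every $\alpha\in(0,\frac12)$, there is a $K$ satisfying (1.1) with $\beta_c^*<\beta_c<\infty$.*

*III. Corollaries.* The first is a special case of Theorem 1.3.

**Corollary 1.6** (Conjecture 1.11 of [CdH]). *If (1.1) holds with $\alpha>0$ and $\chi=\infty$, then $\beta_c=0$ for all $\mu_0$.*

**Corollary 1.7.** *Suppose that $\alpha>0$. The set of relevant $\beta$ is $(\beta_c,\infty)$. Weak disorder holds for $\beta<\beta_c$, and strong disorder for $\beta>\beta_c$. If $\alpha\ge\frac12$, then $\beta_c=\beta_c^*$.*

**Corollary 1.8.** *Let the charges be Gaussian and let $\sum_nK(n)z^n=1-(1-z)^\alpha$. For all $\alpha<\frac12$ close enough to $\frac12$,*
$$\beta_c^2=-\log\Big(1-\frac{\Gamma(1-\alpha)^2}{\Gamma(1-2\alpha)}\Big).$$

### 1.3. Discussion

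*I. Earlier work.* Under (1.1), [CdH] proves a variational formula for $h_c^{\rm que}$ (Theorem 1.4 there). It then shows that disorder is relevant exactly when two rate functions differ at an explicit measure (Theorem 1.5 there), and deduces $\beta_c\ge\beta_c^*$.

For regularly varying $K$, irrelevance at small $\beta$ when $\chi<\infty$ is due to [Al, To1, La], and the case $\alpha=0$ is treated in [AZ2]. Relevance was established in [DGLT, AZ1, GLT] and completed by Berger and Lacoin [BL], who proved Corollary 1.6 under regular variation. Lacoin [La] showed, again under regular variation, that weak disorder implies irrelevance.

For $\pm1$ charges, the alternative between weak and strong disorder is the coin tossing problem of Harris and Keane [HK]. They proved that $\chi=\infty$ forces strong disorder. Levin, Pemantle and Peres [LPP] showed that a phase transition can occur when $\chi<\infty$.

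For directed polymers in a space-time environment, Junk and Lacoin [JL1, JL2] proved that the thresholds for strong disorder and for exponential decay of the partition function coincide. Moments in the weak disorder phase of that model are studied in [Ju, JL3].

*II. Contribution of this paper.* To our knowledge, the passage from strong disorder to a shift of the critical point was not known for pinning. Neither was the value of $\beta_c$ in a case where $0<\beta_c<\infty$. Theorem 1.3 removes all regularity assumptions from the relevance criterion of [BL] and from [AZ2]. Corollary 1.7 identifies $\beta_c$ with the threshold studied in [LPP].

**Remark 1.9.** Under (1.1) we have $\vartheta^{-1}-1=\alpha$, and (1.3) is a finite-volume form of the formula in [CdH]. Its proof uses the rare-stretch strategy of [BG, GT]. The new feature is that $K$ is arbitrary.

**Remark 1.10.** The route from (b) to (a) is modelled on [JL1, JL2]: a heavy tail for pinned partition functions, then a spine construction, then fractional moments (for the latter see also [To2, DGLT]). The quadratic functional in Section 5 adapts an idea of [CH, JL1], which we turn into a short maximal inequality of Lenglart type. Lemmas 8.1 and 8.2 have counterparts in [JL3] and [Ju]. The third-moment expansion in Section 8.3 is organized as in [CSZ].

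**Remark 1.11.** Whether weak disorder always holds at the $L^2$ threshold is left open for directed polymers in [JL2]. For pinning, Theorem 1.5(i) and its proof give a negative answer.

**Remark 1.12.** We do not decide between weak and strong disorder at $\beta=\beta_c$ when $\alpha=\frac12$ and $\chi<\infty$. For $\alpha\in[\frac25,\frac12)$ we have no explicit test for $\beta_c=\beta_c^*$ that covers every $K$.

### 1.4. Outline

Section 2 collects basic facts, and Section 3 proves Theorem 1.1. Sections 4–6 prove the three main implications behind Theorem 1.2. They are assembled in Section 7, which also contains the proof of Theorem 1.3. Section 8 treats the critical temperature. Constants $C$ may change from line to line.

## 2. Preparations

### 2.1. Moments and tails

In this subsection and in Section 3, $h$ is arbitrary and $Z_n$ stands for $Z_n^{\beta,h}$. Let $Z_{x,y}$ be $Z_{y-x}$ computed from the charges $\omega_{x+1},\dots,\omega_y$. Let $Z_{x,y}^{(m)}$ be the contribution to it of paths with exactly $m$ jumps, and $Z_y^{(m)}=Z_{0,y}^{(m)}$. Put $Z_n^*=\max_{0\le m\le n}Z_m$ and $Z^*=\sup_nZ_n$.

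For $x\le y\le z$ we have $Z_{x,z}\ge Z_{x,y}Z_{y,z}$, with independent factors. Hence, for $p>0$,
$$\mathbb EZ_n^p>1\text{ for some }n\iff\sup_n\mathbb EZ_n^p=\infty.\tag{2.1}$$

**Lemma 2.1.** *Let $p>0$.*

- (i) *If $\mathbb EZ_n^p\le1$ for all $n$, then $\mathbb P(Z^*>v)\le v^{-p}$ for all $v>1$.*
- (ii) *Otherwise there is a $C$ such that, for every large $t$, there exist $1\le m\le n\le C\log t$ with $\mathbb P(Z_n^{(m)}\ge t)\ge t^{-p}$.*

*Proof.* Suppose that the tail bound in (i) fails at some $v>1$. Then $\pi:=\mathbb P(Z_\ell^*\ge v)>v^{-p}$ for some $\ell$. Restarting at the first time the level $v$ is reached, we get
$$\mathbb P(Z^*_{k\ell}\ge v^k)\ge\pi^k,\qquad k\in\mathbb N.\tag{2.2}$$
So $\sum_{n\le k\ell}\mathbb EZ_n^p\ge(\pi v^p)^k$ grows exponentially. This proves (i).

In case (ii), continuity gives $\mathbb EZ_n^q>1$ for some $n$ and some $q<p$. By (2.1), $\mathbb E(Z^*)^q=\infty$. Thus the tail bound in (i) fails, and (2.2) holds. Choose $w\in(1,v)$ with $\pi>w^{-p}$, and let $k=\lceil\log t/\log w\rceil$. For large $t$ we have $v^k\ge k\ell t$. Since $Z_n=\sum_{m\le n}Z_n^{(m)}$, some pair $1\le m\le n\le k\ell$ satisfies
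$$\mathbb P(Z_n^{(m)}\ge t)\ge\pi^k(k\ell)^{-2}\ge t^{-p}.\qquad\square$$

### 2.2. The martingale

Here, and from Section 4 onward, $h=\log M(\beta)$. Let $\mathcal F_n=\sigma(\omega_1,\dots,\omega_n)$, $\xi_n=\zeta_n-1$ and $W^*=\sup_nW_n$. For $n\ge1$,
$$Z_n=\zeta_nY_n,\qquad Y_n:=\sum_{m=0}^{n-1}Z_mK(n-m)\le Z_{n-1}^*,\tag{2.3}$$
and $Y_n$ is $\mathcal F_{n-1}$-measurable. Splitting at the last renewal gives the first identity below, and telescoping the product of the $\zeta_k$ gives the other two:
$$W_n=\sum_{m=0}^nZ_m\bar K(n-m)=1+\sum_{m=1}^n\xi_mY_m,\qquad Y_n=u(n)+\sum_{m=1}^{n-1}u(n-m)\xi_mY_m.\tag{2.4}$$

Let $\mu_\beta(dx)=e^{\beta x}\mu_0(dx)/M(\beta)$. Define $\tilde{\mathbb P}$ by first sampling $\tau$, and then sampling independent charges with law $\mu_\beta$ on $\tau$ and law $\mu_0$ off $\tau$. Under $\tilde{\mathbb P}$ the *words* $(\omega_{\tau_{i-1}+1},\dots,\omega_{\tau_i})$, $i\ge1$, are i.i.d. The law of the charges on $\mathcal F_n$ has density $W_n$ with respect to $\mathbb P$. Whenever we compare $\tilde{\mathbb P}$ with $\mathbb P$, we mean the law of the charges.

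**Lemma 2.2** (cf. [LPP, Section 3]). *Either strong disorder holds and $\tilde{\mathbb P}\perp\mathbb P$, or weak disorder holds, $W_n\to W_\infty$ in $L^1$, and $\tilde{\mathbb P}$ is equivalent to $\mathbb P$. Strong disorder at $\beta$ implies strong disorder at every $\beta'>\beta$.*

*Proof.* Changing finitely many charges changes $\log W_n$ by a bounded amount. Hence $\mathbb P(W_\infty>0)\in\{0,1\}$ by Kolmogorov's law. Also $\mathbb EW_\infty=\tilde{\mathbb P}(W^*<\infty)\in\{0,1\}$, by the Lebesgue decomposition and the Hewitt–Savage law for the words. This gives the dichotomy.

Under strong disorder, $\{W^*=\infty\}$ is an increasing $\mathbb P$-null event of full $\tilde{\mathbb P}$-measure. This event keeps full measure when $\mu_\beta$ is replaced by the stochastically larger $\mu_{\beta'}$. $\square$

Let $U$ be the renewal function with weights $\sigma^2u(n)^2$, that is, $U(0)=1$ and $U(n)=\sigma^2\sum_{m<n}U(m)u(n-m)^2$. By (2.4),
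$$\sigma^2\,\mathbb EY_n^2=U(n)\quad(n\ge1),\qquad \mathbb EW_n^2=\sum_{m=0}^nU(m).\tag{2.5}$$
For $\beta>0$, the function $U$ is summable if and only if $\sigma^2\chi<1$, and it is bounded if and only if $\sigma^2\chi\le1$. Together with (2.1), this gives
$$\beta<\beta_c^*\ \Longrightarrow\ \text{weak disorder},\qquad\qquad(\mathrm M_2)\iff\beta>\beta_c^*.\tag{2.6}$$

## 3. The variational formula: Proof of Theorem 1.1

*Step 1: Necessity.* If $f(\beta,h)>0$, then (1.2) gives $\|Z_n\|_\vartheta\ge\|Z_n\|_0>1$ for some $n$. When $\vartheta=0$, the converse also follows from (1.2).

*Step 2: Sufficiency.* Let $\vartheta>0$, and suppose that $\|Z_{n_0}\|_\vartheta>1$. Choose $0<\theta<\theta_1<\theta_2<\vartheta$ with $\mathbb EZ_{n_0}^\theta>1$. There are arbitrarily small $\varepsilon$ for which $B=\{y:K(y)\ge\varepsilon\}$ has at least $\varepsilon^{-\theta_2}$ elements. Indeed, otherwise $\sum_yK(y)^{\theta'}$ would be finite for all $\theta'>\theta_2$.

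For such an $\varepsilon$, put $t=\varepsilon^{-\theta_1/\theta}$. By Lemma 2.1(ii), there is an $n\le C\log t$ with $\mathbb P(Z_n\ge t)\ge\varepsilon^{\theta_1}$. Pick $y_1<\dots<y_r$ in $B$ with gaps larger than $n$, where $r\ge|B|/(n+1)$.

Let $J$ be the first $i$ with $Z_{y_i,y_i+n}\ge t$. On the event $F$ that there is no such $i$, let $J=r$. The trials are independent of each other and of $(\omega_{y_i})_{i\le r}$, so
$$\mathbb P(F)\le\exp\big(-\varepsilon^{\theta_1-\theta_2}/(n+1)\big),\qquad\mathbb E\omega_{y_J}=0.$$
Every large integer is a sum of elements of a fixed finite subset of the support of $K$. Retaining a single path, we therefore get $\|(\log Z_n)^-\|_2\le Cn$.

The time $T=y_J+n$ is a bounded stopping time, and $Z_T\ge\varepsilon e^{\beta\omega_{y_J}-h}Z_{y_J,T}$. Hence
$$\mathbb E\log Z_T\ge\log\varepsilon-h+(1-\mathbb P(F))\log t-Cn\,\mathbb P(F)^{1/2}.$$
This is positive for small $\varepsilon$, because $\theta_1>\theta$. Repeating the construction from $T$ onward and applying the law of large numbers, we obtain $f(\beta,h)>0$.

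The condition on $\|Z_n\|_\vartheta$ is open in $h$. So the first assertion of the theorem follows.

*Step 3: The formula.* Apply the Gibbs variational principle first to the sum over $I$ that defines $Z_n$, and then to the integral over $\omega$. With the chain rule for relative entropy, this gives
$$\log\|Z_n\|_\vartheta=\sup_{Q\in\mathcal C_n}\Big[E_Q\sum_{k\in I}(\beta\omega_k-h)-H(Q|Q_{0,n})-(\vartheta^{-1}-1)H(Q^\omega|\mu_0^{\otimes n})\Big].$$
The right-hand side is positive for some $n$ exactly when $h$ is smaller than the supremum in (1.3). $\square$

## 4. Weak disorder implies irrelevance

**Proposition 4.1.** *For arbitrary $K$, weak disorder at $\beta$ implies irrelevance at $\beta$.*

*Proof. Step 1: A fixed number of jumps.* Let $G_N=\sum_yZ_y^{(N)}$. The measure $G_N\,d\mathbb P$ is obtained by tilting the charges only at $\tau_1,\dots,\tau_N$, so it is stochastically dominated by $\tilde{\mathbb P}$. Since $\{G_N\le c\}$ is a decreasing event,
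$$\tilde{\mathbb P}(G_N\le c)\le\mathbb E[G_N;G_N\le c]\le c.$$
Now $\mathbb P\ll\tilde{\mathbb P}$. So for each $\varepsilon\in(0,1)$ there is a $c\in(0,\varepsilon)$ with $\mathbb P(G_N\le c)\le\varepsilon$ for all $N$.

*Step 2: An adapted choice of endpoint.* Let $x$ be the least integer with $\mathbf P(\tau_N>x)\le c^2$. Choose $L$ with $\mathbf P(x\le\tau_N\le L)\ge c^2$, and let $\rho$ be the law of $\tau_N$ conditioned on this event. By Markov's inequality, the event $A=\{\sum_{y\le x}Z_y^{(N)}\ge c/2\}$ satisfies $\mathbb P(A^c)\le\varepsilon+2c\le 3\varepsilon$.

Define $\nu_1\ge0$, $r$ and $\nu$ by
$$\sum_{y'\le y}\nu_1(y')=1\wedge\frac2c\sum_{y'\le y\wedge x}Z_{y'}^{(N)},\qquad r=1-\sum_y\nu_1(y),\qquad\nu=\nu_1+r\rho.$$
Then $\nu$ is a probability vector on $\{1,\dots,L\}$ and $0\le r\le1_{A^c}$. Moreover $\nu(y)$ is $\mathcal F_y$-measurable, because $\rho$ is supported on $y\ge x$.

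*Step 3: Iteration.* Put $g_0=1$ and $g_{k+1}(z)=\sum_{y=1}^LZ_{z,z+y}^{(N)}\,g_k(z+y)$. Then
$$2g_{k+1}(0)\ge\sum_y\nu_1(y)\,\frac c2\,g_k(y)+\sum_{y:\rho(y)>0}r\rho(y)\,\frac{Z_y^{(N)}}{\rho(y)}\,g_k(y).$$
Also $Z_y^{(N)}/\rho(y)\ge c^2\,\mathbf E[\prod_{i\le N}\zeta_{\tau_i}\mid\tau_N=y]$. Jensen's inequality yields
$$\log g_{k+1}(0)\ge\sum_y\nu(y)\log g_k(y)-\log\frac4{c^2}-1_{A^c}\,\mathbf E\Big[\sum_{i\le N}|\log\zeta_{\tau_i}|\ \Big|\ x\le\tau_N\le L\Big].$$
The variable $g_k(y)$ is independent of $\mathcal F_y$ and has the law of $g_k(0)$. Taking expectations and using the Cauchy–Schwarz inequality, we get
$$\mathbb E\log g_k(0)\ge-k\big[\log(4/c^2)+N\sqrt{3\varepsilon}\,\|\log\zeta_1\|_2\big].$$

Given $\delta>0$, choose $\varepsilon$ and then $N$ so that the bracket is at most $\delta N/2$. The sum $S_k=\sum_{n\le kL}Z_n^{\beta,h-\delta}$ is at least $e^{\delta kN}g_k(0)$. Hence $\mathbb E\log S_k\ge\delta kN/2$.

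If $f(\beta,h-\delta)\le0$, then $k^{-1}\log^+S_k\to0$ almost surely. The convergence also holds in $L^1$, since $\mathbb ES_k\le e^{Ck}$. This is a contradiction, so $h_c^{\rm que}(\beta)\ge \log M(\beta)-\delta$. $\square$

## 5. Strong disorder implies growth of moments

**Proposition 5.1.** *Let $K$ be arbitrary and $\beta>\beta_c^*$. If $\mathbb EZ^*<\infty$, then $\mathbb EW^*<\infty$. Consequently, strong disorder at $\beta$ implies $(\mathrm M_p)$ for all $p>1$.*

*Proof. Step 1: A submartingale.* Choose $L$ with $\eta:=\sigma^2\sum_{j=1}^Lu(j)^2-1>0$. Put
$$Y_{n,j}=\mathbb E[Y_{n+j}\mid\mathcal F_n],\qquad \Gamma_n=\sum_{j=1}^LY_{n,j}^2.$$
By (2.3) and induction on $j$, we have $Y_{n,j}\le Z_n^*$. Thus $\Gamma_n\le L(Z_n^*)^2$. By (2.4),
$$Y_{n,j}=Y_{n-1,j+1}+u(j)\xi_nY_n,\qquad Y_{n-1,1}=Y_n.$$
It follows that $\mathbb E[\Gamma_n\mid\mathcal F_{n-1}]\ge\Gamma_{n-1}+\eta Y_n^2$. For every bounded stopping time $S$, therefore,
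$$\eta\,\mathbb E\sum_{n=1}^SY_n^2\le L\,\mathbb E(Z_S^*)^2.\tag{5.1}$$

*Step 2: The overshoot.* Fix $R\ge1$ with $L\,\mathbb E[\zeta_1^2;\zeta_1>R]\le\eta/2$. For $t\ge1$, let $T=\inf\{n:Z_n>t\}$ and $S=T\wedge n_0$ with $n_0\ge1$. By (2.3), $Y_S\le Z_{S-1}^*\le t$. So $Z_S>Rt$ forces $\zeta_S>R$, and
$$(Z_S^*)^2\le R^2(Z^*\wedge t)^2+\sum_{n=1}^SY_n^2\zeta_n^21_{\{\zeta_n>R\}}.$$
Insert this in (5.1). By the choice of $R$, the last sum can be absorbed into the left-hand side. Letting $n_0\to\infty$, we obtain
$$\mathbb E\sum_{n\le T}Y_n^2\le C\,\mathbb E(Z^*\wedge t)^2,$$
with $C$ independent of $t$.

*Step 3: Conclusion.* By (2.4), Doob's inequality for $W_{n\wedge T}-1$ gives
$$\mathbb P(W^*>1+t)\le\mathbb P(Z^*>t)+Ct^{-2}\,\mathbb E(Z^*\wedge t)^2.$$
Since $\int_0^\infty t^{-2}(z\wedge t)^2dt=2z$, integration over $t\ge1$ yields $\mathbb EW^*\le2+C\,\mathbb EZ^*$.

Finally, if $(\mathrm M_p)$ fails for some $p>1$, then $\mathbb EZ^*<\infty$ by Lemma 2.1(i). In that case $(W_n)$ is uniformly integrable and weak disorder holds. $\square$

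## 6. Growth of moments implies relevance

Let $K_N(y)=\mathbf P(\tau_N=y)$ and $D_N(\theta)=\sum_yK_N(y)^\theta$. For $\theta<1$, concavity shows that $D_N(\theta)$ is nondecreasing in $N$. We use the following condition:
$$\text{for some }\theta\in(0,1)\text{ and }b<\infty,\quad D_N(\theta)\le N^b\text{ for infinitely many }N.\tag{G}$$

For $i\le j$, define $X_{i,j}=Z^{(j-i)}_{\tau_i,\tau_j}$ under $\tilde{\mathbb P}$. This is a function of the words $i+1,\dots,j$, and $X_{i,k}\ge X_{i,j}X_{j,k}$. For $\phi\ge0$,
$$\tilde{\mathbb E}\big[\phi(X_{0,N});\tau_N=y\big]=\mathbb E\big[Z_y^{(N)}\phi(Z_y^{(N)})\big].\tag{6.1}$$

**Proposition 6.1.** *If (G) holds and $(\mathrm M_p)$ holds for all $p>1$, then disorder is relevant.*

*Proof. Step 1: A finite-size estimate.* Let $s=(1-\theta)/2$ and
$$a_j=\tilde{\mathbb E}X_{0,j}^{-s}=\sum_y\mathbb E\big(Z_y^{(j)}\big)^{1-s}.$$
Take $N$ large and as in (G). By (6.1) and Jensen's inequality, for all $j\le N$,
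$$a_j^2\le\tilde{\mathbb E}X_{0,j}^{-2s}\le D_j(\theta)\le N^b.\tag{6.2}$$

Fix $d>(1+b)/s$. Apply Lemma 2.1(ii) with $t=N^d$ and $p=1+1/(2d)$. By (6.1), there is an $m\le C\log N$ with
$$\tilde{\mathbb P}(X_{0,m}\ge t)\ge t^{1-p}=N^{-1/2}.$$
Consider the independent events $\{X_{j,j+m}\ge t\}$, where $j$ is a multiple of $m$ and $j+m\le N$. On the event with index $j$ we have $X_{0,N}\ge tX_{0,j}X_{j+m,N}$, and the last two factors are independent. On the event that none of them occurs we use the Cauchy–Schwarz inequality. With (6.2), this gives
$$a_N\le N\cdot N^{-ds}N^b+N^{b/2}\exp\big(-\tfrac12\lfloor N/m\rfloor N^{-1/2}\big).$$
Hence $a_N<1$ for some $N$.

*Step 2: Shift of the critical point.* The sequence $(a_j)$ is finite and submultiplicative, so it decays exponentially. For small $\delta>0$,
$$\sum_{n\ge1}\mathbb E\big(Z_n^{\beta,h-\delta}\big)^{1-s}\le\sum_{j\ge1}e^{\delta j}a_j<\infty.$$
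Thus $Z_n^{\beta,h-\delta}\to0$ almost surely, and $h_c^{\rm que}(\beta)\le\log M(\beta)-\delta$. $\square$

**Lemma 6.2.** *Condition (G) holds if $\alpha>0$. It also holds if $\chi=\infty$ and $\vartheta<1$.*

*Proof.* Suppose that $\alpha>0$. Take $0<a<\alpha\wedge1$ and $\theta\in(1/(1+a),1)$. Since $\mathbf E\tau_N^a\le N\mathbf E\tau_1^a$, Hölder's inequality gives
$$D_N(\theta)\le(\mathbf E\tau_N^a)^\theta\Big(\sum_{y\ge1}y^{-a\theta/(1-\theta)}\Big)^{1-\theta}\le CN.$$

In the second case we use a Fourier argument in the spirit of Halász [Ha]. Since $u=\sum_nK_n$ is not in $\ell^2$, we have $\sum_n\|K_n\|_{\ell^2}=\infty$. With $\hat K(t)=\mathbf Ee^{2\pi it\tau_1}$, it follows that
$$\int_0^1|\hat K(t)|^{2n}dt\ge n^{-3}$$
for infinitely many $n$. For large such $n$, the set $\Lambda=\{t\in[0,1]:|\hat K(t)|^2\ge1-n^{-1/2}\}$ has measure $|\Lambda|\ge n^{-3}-e^{-\sqrt n}\ge n^{-4}$.

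For $x\in\mathbb Z$, define
$$d(x)=\Big(\frac1{|\Lambda|}\int_\Lambda|1-e^{2\pi itx}|^2dt\Big)^{1/2}.$$
This function is subadditive. If $d(x)\le1$, then $|\int_\Lambda e^{2\pi itx}dt|\ge|\Lambda|/2$. By Parseval's identity, at most $4n^4$ integers satisfy $d(x)\le1$. Moreover,
$$\sum_{x,x'}K(x)K(x')d(x-x')^2=\frac2{|\Lambda|}\int_\Lambda(1-|\hat K|^2)\le2n^{-1/2}.$$
So there is an $x_0$ with $\sum_xK(x)d(x-x_0)^2\le2n^{-1/2}$.

Let $N=\lfloor n^{1/8}\rfloor$. Write $K=K_{\rm g}+K_{\rm b}$, where $K_{\rm g}$ is the restriction of $K$ to $\{x:d(x-x_0)\le1/N\}$. By Markov's inequality, $K_{\rm b}$ has mass at most $2N^{-2}$. Fix $\theta_1\in(\vartheta,1)$ and let $\theta=(1+\theta_1)/2$. The Cauchy–Schwarz inequality gives $\sum_xK_{\rm b}(x)^\theta\le C/N$.

For $i\le N$, the convolution power $K_{\rm g}^{*i}$ is supported on $ix_0+\{d\le1\}$. Hence $\sum_xK_{\rm g}^{*i}(x)^\theta\le4n^4$. The functional $\phi\mapsto\sum_x\phi(x)^\theta$ is subadditive, and it is submultiplicative under convolution. Expanding $(K_{\rm g}+K_{\rm b})^{*N}$, we find for large $N$ that
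$$D_N(\theta)\le4n^4\sum_{j=0}^N\binom Nj\Big(\frac CN\Big)^j\le4e^Cn^4\le N^{33}.\qquad\square$$

## 7. Characterization of disorder relevance

### 7.1. Proof of Theorem 1.2

*(a) ⇒ (b).* Strong disorder follows from Proposition 4.1. By the same proposition and (2.6), disorder is irrelevant at $\beta=0$ and at every $\beta<\beta_c^*$. It is also irrelevant at $\beta_c^*$, when this is finite, because the convex function $h_c^{\rm que}$ is continuous on $(0,\infty)$.

*(b) ⇒ (c)* is Proposition 5.1. *(c) ⇒ (a)* follows from Proposition 6.1 and Lemma 6.2. *(c) ⇒ (d)* is trivial.

*(d) ⇒ (b).* Since $p_\alpha\le2$, property $(\mathrm M_2)$ holds, and so $\beta>\beta_c^*$ by (2.6). To prove strong disorder we adapt the long-run test of [LPP].

By continuity, $(\mathrm M_p)$ holds for some $p\in(1,p_\alpha)$. Choose $0<a<\alpha\wedge\frac12$ with $p(1-a)<1$. For large $t$, take $m\le n\le C\log t$ from Lemma 2.1(ii), and put $\pi=\mathbb P(Z_n^{(m)}\ge t)$. Then $t^{-p}\le\pi\le t^{-1}$. Fix $\varepsilon>0$ and let
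$$R=\lfloor\varepsilon/\pi\rfloor,\qquad N=\lfloor\varepsilon R^a\rfloor,\qquad A=\big\{Z_{x,x+n}^{(m)}\ge t\text{ for some }0\le x<R\big\}.$$
Then $\mathbb P(A)\le\varepsilon$ and $\mathbf P(\tau_N\ge R)\le\varepsilon\,\mathbf E\tau_1^a$.

Under $\tilde{\mathbb P}$, consider the events $\{\tau_{j+m}-\tau_j=n,\ X_{j,j+m}\ge t\}$, where $j\le N$ is a multiple of $m$. They are independent, and each has probability at least $t\pi$ by (6.1). The sum of their probabilities is at least
$$\frac Nm\,t\pi\ge c_\varepsilon\frac{t\pi^{1-a}}{\log t}\ge c_\varepsilon\frac{t^{1-p(1-a)}}{\log t}\longrightarrow\infty .$$
If one of them occurs and $\tau_N<R$, then $A$ occurs. So $\tilde{\mathbb P}(A)\ge1-\varepsilon\mathbf E\tau_1^a-o(1)$ as $t\to\infty$. Since $\varepsilon$ is arbitrary, $\tilde{\mathbb P}\perp\mathbb P$. $\square$

### 7.2. Proof of Corollary 1.7

The set of relevant $\beta$ is open by (d). By (b) and Lemma 2.2 it is a half-line or empty, so it equals $(\beta_c,\infty)$. By (2.6), the threshold for strong disorder is at least $\beta_c^*$. By (b), this threshold therefore equals $\beta_c$. If $\alpha\ge\frac12$, then $p_\alpha=2$, and (d) together with (2.6) gives $\beta_c=\beta_c^*$. $\square$

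### 7.3. Proof of Theorem 1.3

If $\chi<\infty$, then $\beta_c^*>0$, and irrelevance for $\beta<\beta_c^*$ follows from (2.6) and Proposition 4.1.

Suppose that $\vartheta=1$. For $h'<\log M(\beta)$, the homogeneous partition function $\mathbb EZ_n^{\beta,h'}$ is unbounded in $n$. So Theorem 1.1 gives $h_c^{\rm que}(\beta)=\log M(\beta)$.

Now let $\chi=\infty$, $\vartheta<1$ and $\beta>0$. By Propositions 5.1 and 6.1 and Lemma 6.2, it suffices to prove strong disorder. For coins this is the theorem of [HK]; we include an argument for general $\mu_0$. Put
$$\chi_n=\sum_{k=1}^nu(k)^2,\qquad S_n=\sum_{k=1}^nu(k)1_{\{k\in\tau\}},\qquad V_n=\sum_{k=1}^nu(k)\omega_k.$$
Then $\mathbf ES_n=\chi_n$, and by the Cauchy–Schwarz inequality
$$\mathbf ES_n^2\le2\sum_{1\le j\le k\le n}u(j)^2u(k)u(k-j)\le2\chi_n(1+\chi_n).$$
The Paley–Zygmund inequality gives $\mathbf P(S_n\ge\chi_n/2)\ge1/16$ for large $n$.

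Let $b>0$ be the mean of $\mu_\beta$. Under $\tilde{\mathbb P}$ and given $\tau$, the variable $V_n$ has mean $bS_n$ and variance $O(\chi_n)$. So the event $\{V_n\ge b\chi_n/4\}$ has $\tilde{\mathbb P}$-probability at least $1/16-o(1)$, while its $\mathbb P$-probability tends to 0. By Lemma 2.2, strong disorder holds. $\square$

## 8. The critical temperature: Proof of Theorems 1.4 and 1.5

### 8.1. Two lemmas

**Lemma 8.1.** *Let $K$ be arbitrary. If weak disorder holds and $(\mathrm M_q)$ fails, then $W^*\in L^p$ for all $1\le p<q$.*

*Proof.* Let $W_\ell(y)$ be $W_\ell$ computed from the charges after $y$. For $y>n$, put $\nu_n(y)=\sum_{m\le n}Z_mK(y-m)$. Then $\nu_n(y)\le Z_n^*$ and $\sum_{y>n}\nu_n(y)=W_n$. Splitting at the first renewal after $n$ and using convergence in $L^1$, we get
$$W_\infty=\sum_{y>n}\nu_n(y)\,\zeta_yW_\infty(y).$$
Replace $W_\infty(y)$ by $W_\ell(y)$, and put $\varepsilon_\ell=\mathbb E|W_\infty-W_\ell|$. The variables $\zeta_yW_\ell(y)$ are $\ell$-dependent, with mean 1 and finite variance. Hence
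$$\mathbb E\big[|W_\infty-W_n|\,\big|\,\mathcal F_n\big]\le\varepsilon_\ell W_n+C_\ell(Z_n^*W_n)^{1/2}.\tag{8.1}$$

Let $t\ge1$, $\delta\le1$ and $T=\inf\{n:W_n>t\}$. On $\{T<\infty,\ Z_T^*\le\delta t\}$ we have $W_T\le W_{T-1}+Z_T\le2t$. Doob's inequality after time $T$, combined with (8.1), gives
$$\mathbb P(W^*>3t)\le\big(2\varepsilon_\ell+C_\ell\sqrt{2\delta}\big)\,\mathbb P(W^*>t)+\mathbb P(Z^*>\delta t).$$
Choose $\ell$ and then $\delta$ so that the prefactor is at most $3^{-p}/2$. Multiply by $t^{p-1}$, integrate over $[1,R]$, absorb the first term on the right, and let $R\to\infty$. This yields $\mathbb E(W^*)^p\le C+C\,\mathbb E(Z^*)^p$, which is finite by Lemma 2.1(i). $\square$

We will use the von Bahr–Esseen inequality [BE]: if $(d_m)$ are the increments of a martingale, the initial value included, and $1\le p\le2$, then $\mathbb E|\sum d_m|^p\le2\sum\mathbb E|d_m|^p$.

**Lemma 8.2.** *Assume (1.1) with $\alpha\in(0,\frac12)$. If at $\beta$ the martingale $(W_n)$ is bounded in $L^q$ for some $q>p_\alpha$, then $\beta<\beta_c$.*

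*Proof.* Fix $p\in(p_\alpha,q\wedge2)$.

*Step 1: $\sum_n\mathbb EZ_n^p<\infty$.* Let $\varepsilon>0$ be small and $b=\lfloor n^{1-\varepsilon}\rfloor$. Write $Z_n=Z_n^\le+Z_n^>$, according to whether or not all jumps are at most $b$.

With $\gamma=n^{-\varepsilon/2}/b$, condition (1.1) gives, for large $n$,
$$\sum_{k\le b}K(k)e^{\gamma k}\le1-\bar K(b)+2\gamma\sum_{k\le b}kK(k)=1-b^{-\alpha+o(1)}+n^{-\varepsilon/2}b^{-\alpha+o(1)}\le1.$$
The renewal function of a subprobability is at most 1. Hence $\mathbb EZ_n^\le\le e^{-\gamma n}\le \exp(-n^{\varepsilon/2})$. Since $Z_n^\le\le W_n$ is bounded in $L^q$, interpolation shows that $\|Z_n^\le\|_p$ decays faster than any power of $n$.

If a jump from $i$ to $j$ is longer than $b$, then $[i,j)$ contains a multiple $x$ of $b$. Therefore
$$Z_n^>\le\max_{k>b}K(k)\sum_{x\in b\mathbb N_0,\,x<n}\Big(\sum_{i=0}^xZ_i\Big)\Big(\sum_{j=x+1}^n\zeta_jZ_{j,n}\Big).$$
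The two inner sums are independent. By (2.4), the first is at most $W_x/\bar K(n)$, so its $L^p$ norm is at most $n^{\alpha+o(1)}$. By time reversal, the same bound holds for the second. Thus
$$\|Z_n^>\|_p\le n^{\alpha-1+(2+\alpha)\varepsilon+o(1)}.$$
Since $p(1-\alpha)>1$, the claim follows for small $\varepsilon$.

*Step 2: Raising $\beta$.* Let $\beta'>\beta$, and mark quantities at $\beta'$ with a prime. As functions of $\omega_1$, the variables $\zeta_1$ and $\zeta_1'$ are nondecreasing and have mean 1, and $\zeta_1'-\zeta_1$ changes sign once, from negative to positive. So $\zeta_1'$ dominates $\zeta_1$ in convex order.

By Strassen's theorem [St], we can construct i.i.d. pairs $(\zeta_m,\zeta_m')$ with the correct marginals and $\mathbb E[\zeta_m'\mid\zeta_m]=\zeta_m$. Then $\kappa^2:=\mathbb E(\zeta_1'-\zeta_1)^2=\sigma'^2-\sigma^2$ tends to 0 as $\beta'\downarrow\beta$. Replacing the weights one at a time gives
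$$Z_n'=Z_n+\sum_{m=1}^nY_m'(\zeta_m'-\zeta_m)Z_{m,n}.$$
Given all the $\zeta_k$, the summands are martingale differences in $m$. Each is a product of three independent factors, and $\mathbb E(Y_m')^p\le\mathbb E(Z_m')^p$. Hence
$$\mathbb E(Z_n')^p\le2\,\mathbb EZ_n^p+2\kappa^p\sum_{m=1}^n\mathbb E(Z_m')^p\,\mathbb EZ_{n-m}^p.$$
By Step 1, $2\kappa^p\sum_{n\ge0}\mathbb EZ_n^p<1$ when $\beta'$ is close to $\beta$. Summing over $n$ then gives $\sum_n\mathbb E(Z_n')^p<\infty$. So $(\mathrm M_p)$ fails at $\beta'$ by (2.1), and $\beta'\le\beta_c$ by Theorem 1.2 and Corollary 1.7. $\square$

### 8.2. Proof of Theorem 1.4

Lemmas 8.1 and 8.2 show that weak disorder at $\beta_c$ forces $(\mathrm M_q)$ at $\beta_c$ for every $q>p_\alpha$.

If $\beta_c=\beta_c^*$, then $(\mathrm M_2)$ fails at $\beta_c$ by (2.6). Since $2>p_\alpha$, strong disorder holds. This is (i).

Now let $\beta_c>\beta_c^*$. Disorder is irrelevant at $\beta_c$. By Theorem 1.2, weak disorder holds there and $(\mathrm M_{p_\alpha})$ fails. Lemma 8.1 and the first sentence of this proof give (ii). $\square$

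### 8.3. Proof of Theorem 1.5(i) and Corollary 1.8

Put $a=1-2\alpha$, and assume $a\le1/10$. Then $A^{-2}/a\le\chi<\infty$. So $\beta_c^*$ is positive, and it is finite for small $a$. We work at $\beta=\beta_c^*$, where $\sigma^2\chi=1$. As $a\downarrow0$, both $\beta_c^*$ and $\kappa:=\mathbb E|\xi_1|^3$ tend to 0, uniformly over the laws $K$ under consideration.

*Step 1: The two-replica renewal function.* The weights $\sigma^2u(n)^2$ form a probability law, whose mass on $[t,\infty)$ is at least $\sigma^2A^{-2}t^{-a}/a$. Splitting at the last renewal before $t$ therefore gives
$$\sigma^2\sum_{\ell<t}U(\ell)\le A^2a\,t^a,\qquad t\in\mathbb N.\tag{8.2}$$

*Step 2: Expansion of the third moment.* We have
$$Y_n=\sum_{I\subset\{1,\dots,n-1\}}\mathbf P(I\cup\{n\}\subset\tau)\prod_{k\in I}\xi_k.$$
In $\mathbb EY_n^3$, a triple $(I_1,I_2,I_3)$ contributes only if each point of the union lies in two or three of the sets. Cutting at the points that lie in all three, we get
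$$\sum_n\mathbb EY_n^3\le B\sum_{j\ge0}(\kappa B)^j.\tag{8.3}$$
Here $B$ is the total weight, summed over $n$, of the configurations without such points.

In such a configuration, group consecutive points that belong to the same pair of sets into *stretches*. Suppose that there are $k$ stretches, with lengths $\ell_1,\dots,\ell_k\ge0$. Let $g_1,\dots,g_{k+1}\ge1$ be the gaps before, between and after them. There are at most $3\cdot2^k$ choices for the sequence of pairs, and the weights are as follows.

- Stretch $i$, summed over its interior points, has weight $\sigma^2U(\ell_i)$.
- The replica absent from stretch $i$ belongs to both neighbouring stretches, where the endpoints $0$ and $n$ count as containing all three replicas. It contributes $u(g_i+\ell_i+g_{i+1})$.
- For $k\ge1$, each inner gap contributes a further factor $u(g_i)$, and each of the two outer gaps a factor $u(g_i)^2$. For $k=0$ the weight is $u(g_1)^3$.

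Consequently,
$$B\le3\sum_{k\ge0}2^k\sum_{g\ge1}u(g)^2(\mathcal T^ku)(g),\qquad(\mathcal T\phi)(g)=\sigma^2\sum_{\ell\ge0}\sum_{g'\ge1}U(\ell)\,u(g+\ell+g')\,u(g')\,\phi(g').$$

*Step 3: A test function.* Let $\phi(g)=g^{-1/4}$. In this step, $C$ denotes absolute constants. For $x\ge1$, splitting the sum at $g'=x$ gives
$$\sum_{g'\ge1}u(x+g')u(g')\phi(g')\le A^2\sum_{g'\ge1}(x+g')^{\alpha-1}(g')^{\alpha-5/4}\le CA^2x^{-a-1/4}.$$
Apply (8.2) on $[0,g)$ and on each interval $[2^jg,2^{j+1}g)$. This gives
$$\sigma^2\sum_{\ell\ge0}U(\ell)(g+\ell)^{-a-1/4}\le CA^2a\,g^{-1/4}.$$
Hence $\mathcal T\phi\le CA^4a\,\phi$. Also $u\le A\phi$ and $\sum_gu(g)^2\phi(g)\le5A^2$. For small $a$ we conclude that $B\le30A^3$ and $\kappa B<1$. By (8.3) and (2.1), property $(\mathrm M_3)$ fails at $\beta_c^*$.

*Step 4: Conclusion.* If weak disorder held at $\beta_c^*$, then $(W_n)$ would be bounded in $L^2$ by Lemma 8.1. This contradicts (2.5), because $\sum_nU(n)=\infty$ when $\sigma^2\chi=1$. So strong disorder holds at $\beta_c^*$. Corollary 1.7 gives $\beta_c\le\beta_c^*$, and Theorem 1.2 gives the reverse inequality. $\square$

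For the law in Corollary 1.8, $u(n)=\Gamma(n+\alpha)/(\Gamma(\alpha)\,n!)$. Gautschi's inequality gives
$$(n+1)^{\alpha-1}\le\Gamma(\alpha)u(n)\le n^{\alpha-1},$$
so we may take $A=4$ for $\alpha$ near $\frac12$. Gauss's summation formula gives $1+\chi=\Gamma(1-2\alpha)/\Gamma(1-\alpha)^2$. For Gaussian charges, $\sigma^2=e^{\beta^2}-1$. Solving $\sigma^2\chi=1$ proves the corollary. $\square$

### 8.4. Proof of Theorem 1.5(ii) and (iii)

(ii) Let $\tau'$ be an independent copy of $\tau$, and put
$$F(b)=\lim_{N\to\infty}\frac1N\,\mathbf E\log\mathbf E'\big[e^{b|\tau\cap\tau'\cap[1,\tau_N]|};\,\tau_N\in\tau'\big].$$
Alexander and Berger [AB, Theorem 2.1] prove that, for regularly varying $K$ with $\alpha\in(0,\frac25)$, we have $F(b)=0$ for some $b>\log(1+1/\chi)$. Choose $\beta>\beta_c^*$ with $1+\sigma^2\le e^b$.

Suppose that disorder is relevant at $\beta$. By Theorem 1.2 and the proof of Proposition 6.1, $\tilde{\mathbb E}X_{0,N}^{-s}<1$ for some $N$. Then $\tilde{\mathbb E}\log X_{0,N}>0$, and so $\tilde{\mathbb E}\log X_{0,kN}$ grows at least linearly in $k$. On the other hand, for every $j$,
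$$\tilde{\mathbb E}[X_{0,j}\mid\tau]\le\tilde{\mathbb E}[Z_{\tau_j}\mid\tau]=\mathbf E'\big[(1+\sigma^2)^{|\tau\cap\tau'\cap[1,\tau_j]|};\,\tau_j\in\tau'\big].$$
Jensen's inequality now gives $F(b)>0$, a contradiction. Hence $\beta_c\ge\beta>\beta_c^*$.

(iii) Let $K$ be the law in Corollary 1.8, with the given $\alpha$. Keep each renewal independently with probability $\rho$. The new inter-arrival law is $K^\rho=\sum_{j\ge1}\rho(1-\rho)^{j-1}K^{*j}$, and its renewal function is $\rho u(n)$ for $n\ge1$. The law $K^\rho$ satisfies (1.1), because $K^\rho\ge\rho K$ and
$$K^{*j}(n)\le j\max_{k\ge n/j}K(k)\le Cj^{2+\alpha}n^{-1-\alpha}.$$

Fix $p\in(p_\alpha,2)$. By (2.4) and the von Bahr–Esseen inequality, $\sum_n\mathbb EY_n^p$ is finite, and so $(\mathrm M_p)$ fails, as soon as
$$2\,\mathbb E|\xi_1|^p\,\rho^p\sum_{n\ge1}u(n)^p<1.\tag{8.4}$$
For Gaussian charges, $\mathbb E|\xi_1|^p\le1+(1+\sigma^2)^{p(p-1)/2}$. At the $L^2$ threshold of $K^\rho$, the variance $\sigma^2$ is a constant multiple of $\rho^{-2}$. The left-hand side of (8.4) is then $O(\rho^{p(2-p)})$. For small $\rho$, condition (8.4) therefore holds at $\beta_c^*$, and by continuity slightly beyond it. Thus $\beta_c>\beta_c^*$.

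Finally, $\mathbb EZ_1^{p_\alpha}\to\infty$ as $\beta\to\infty$, so $\beta_c<\infty$ by Theorem 1.2. $\square$

**Remark 8.3.** Apply the argument for (ii) to the laws in Corollary 1.8. It shows that $F(b)>0$ for all $b>\log(1+1/\chi)$. So in the model of [AB] the quenched and annealed critical points can coincide even though the two tail exponents add up to less than 1, contrary to the expectation expressed there.
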